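# Finite orbits of rational maps: a sharp quadratic bound in the number of bad places

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\phi$ be a rational map of any degree with $s$ places of bad reduction. Over any function field, a finite orbit of $\phi$ either is projectively equivalent to a set of constants or has at most $2(s+4)^2$ points. The bound improves to $s^2+O(s^{3/2})$, which is asymptotically sharp. For $s=1$ we determine all possible shapes of finite orbits over every global function field. Over any number field, counting archimedean places as bad, every finite orbit has at most $16(s+3)^2$ points. Earlier degree-independent bounds for finite orbits were exponential in $s$.

## 1. Introduction

Let $K$ be a number field, or a function field in one variable with full constant field $k$. Let $\phi\in K(z)$ be nonconstant. Let $S$ be a finite set of places of $K$, containing the archimedean ones, such that $\phi$ has potentially good reduction at every $v\notin S$. This holds in particular if $\phi$ has good reduction outside $S$. Put $s=|S|$.

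A *finite orbit* is a set $X=\{P_0,\dots,P_{N-1}\}\subset\mathbb P^1(K)$ of $N$ distinct points with
$$P_0\mapsto P_1\mapsto\cdots\mapsto P_{N-1}\mapsto P_m$$
under $\phi$. Its period is $n=N-m$ and its *type* is $(m,n)$. It is a cycle if $m=0$. We write $\omega$ for the number of distinct prime factors of $n$.

### Previous results

For a global field, let $D$ be its degree over $\mathbb Q$ or $\mathbb F_p(t)$. The best general bounds independent of $\deg\phi$ that I know are the following.

- For global function fields and one place of bad reduction, Fabiani [Fa, Theorem 1.3], improving on [CP2], proved $n\le p^D+1$ and $N\le 3p^D+6$.
- For global function fields and good reduction outside $S\neq\emptyset$, Canci and Paladino [CP1, Theorem 1] proved
$$N\le (ps)^{4D}\max\{(ps)^{2D},\,p^{4s-2}\}.$$
- For number fields, Morton and Silverman [MS1] proved a bound for $n$ of the form $(Cs\log 2s)^{4D}$. Canci and Paladino [CP1] proved
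$$N\le\max\{(2^{16s-8}+3)[12s\log 5s]^D,\ [12(s+2)\log(5s+5)]^{4D}\}.$$

For maps of *fixed* degree, Benedetto [Be] (polynomials) and Yap [Ya] (rational maps) bound the total number of rational preperiodic points by $O(s\log s)$, apart from isotrivial cases. Their constants depend on the degree, and Yap's are ineffective. Bounds free of $s$ are known for special families; see [DP], [JX], [Zh]. These results and ours do not imply one another.

### New results

Over a function field, call a subset of $\mathbb P^1(K)$ *constant* if some element of $\mathrm{PGL}_2(K)$ maps it into $\mathbb P^1(k)$. Equivalently, all its cross-ratios lie in $k$. If $k=\mathbb F_q$, a constant set has at most $q+1\le p^D+1$ points.

**Theorem A.** *Let $K$ be a function field and $s\le1$. Then every finite orbit of type other than $(2,2)$ is constant.*

*Suppose $k=\mathbb F_q$, and let $v_0$ be any place. The types of finite orbits of maps of degree at least $2$ with good reduction outside $v_0$ are exactly $(2,2)$ and the pairs $(m,n)$ with $m+n\le q+1$. Hence the maximal cycle length is $q+1$, and the maximal size of a finite orbit is $\max\{q+1,4\}$.*

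This replaces $3p^D+6$ by the exact value for every field. For cycles, constancy is implicit in [Fa, Theorem 5.1 and the proof of Proposition 7.2].

**Theorem B.** *Let $K$ be a function field of any characteristic and genus, and let $s$ be arbitrary. Every nonconstant finite orbit satisfies*
$$N\le 2(s+4)^2\qquad\text{and}\qquad N\le s^2+O(s^{3/2}),$$
*with an absolute implied constant. In particular, if $k=\mathbb F_q$, every finite orbit satisfies*
$$N\le\max\{q+1,\ 2(s+4)^2\}.$$
*If $s-1$ is a prime power, there is a nonconstant cycle of length $(s-1)^2$ over $\mathbb F_{s-1}(t)$. The largest size of a nonconstant finite orbit, over all function fields, is $(1+o(1))s^2$ as $s\to\infty$.*

**Theorem C.** *Let $K$ be a number field. Every finite orbit satisfies $N\le16(s+3)^2$.*

Even for cycles, this replaces the exponent $4D$ in [MS1] by $2$. I do not claim that Theorem C is sharp, and smaller bounds are known in special cases such as $K=\mathbb Q$, $s=1$ [CP1].

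### Method

We use neither unit equations nor primes of small norm. At each place, the logarithmic distance on $X$ is a nonnegative combination of indicator functions of sets $B\times B$. The dynamics allows all the good places to be grouped into $\omega+O(1)$ pieces. By the product formula, the sum over all places has the form $h_x+h_y$. A positivity argument then bounds $N$ by about the square of the number of pieces.

The positivity argument is in the spirit of bounds for equidistant families and equilateral sets [De], [AP]. The refinement giving the leading constant $1$ resembles Mumford's gap principle. At archimedean places we use the conformal barycentre [DE] and a decomposition into balls in the style of [FL]. I also recall that laminar families and kernels of negative type were combined in a square-root bound announced in 2026 for Erdős problem 126, on prime factors of sums. I have not been able to consult that argument, and nothing below depends on it.

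## 2. Local distances as weighted set systems

Sets of at most three points are constant, so we assume $N\ge4$. We identify $P_i$ with $i$.

A *kernel* is a symmetric real function on pairs of distinct points of $X$. Write $f\equiv g$ if $f(x,y)-g(x,y)=a_x+a_y$ for some real numbers $a_x$.

A *system* is a formal sum $w=\sum_B w_B[B]$ over subsets $B\subset X$ with $|B|\ge2$, where all $w_B\ge0$. We read $[B]$ as $0$ if $|B|\le1$. The *blocks* of $w$ are the sets $B$ with $w_B>0$. The kernel of $w$ is
$$w(x,y)=\sum_{B\ni x,y}w_B.$$
A system is *laminar* if any two of its blocks are nested or disjoint.

Normalize the absolute values so that $\prod_v|a|_v=1$ for $a\in K^*$. Choose lifts $\tilde x\in K^2$ of the points of $X$, and put
$$\lambda_v(x,y)=-\log|\det(\tilde x,\tilde y)|_v .$$
Almost all $\lambda_v$ vanish, and $\sum_v\lambda_v=0$. Changing the lifts or the coordinate, even over a valued extension field, does not change the $\equiv$-class of $\lambda_v$.

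Let $v$ be nonarchimedean. If $v\notin S$, choose a coordinate over an extension field in which $\phi$ has good reduction, using the original coordinate when possible. If $v\in S$, use the original coordinate. Lifts of sup-norm $1$ give the usual logarithmic distance $\delta_v\ge0$, and $\delta_v\equiv\lambda_v$. Set $\delta_v(x,x)=\infty$. We use two standard facts [MS2, Propositions 5.1 and 5.2]:
$$\delta_v(x,y)\ge\min\{\delta_v(x,u),\delta_v(u,y)\},\qquad \delta_v(\phi x,\phi y)\ge\delta_v(x,y)\ \text{ if } v\notin S .$$

By the first, for each $\alpha>0$ the condition $\delta_v(x,y)\ge\alpha$ is an equivalence relation $\sim_{v,\alpha}$ on $X$. Put
$$w_v=\int_0^\infty\sum_{B\text{ a class of }\sim_{v,\alpha}}[B]\,d\alpha .$$
This is a laminar system with kernel $\delta_v$, and $w_v=0$ for almost all $v$. For $v\notin S$, call the relations $\sim_{v,\alpha}$ and the blocks of $w_v$ *good*.

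**Lemma 2.1.** *For each good relation $\sim$ there are $a\le m$ and $d\mid n$ such that, for $i\ne j$,*
$$i\sim j\iff i,j\ge a\ \text{ and }\ i\equiv j\pmod d .$$
*Each class $B$ with $|B|\ge2$ satisfies $\phi^d(B)\subset B$.*

*Proof.* The relation is preserved by $\phi$, so $X/{\sim}$ is a finite orbit of the induced map. Its type $(a,d)$ satisfies $a\le m$ and $d\mid n$. Both assertions follow. ∎

We call $d$ the *step* of the relation and of its blocks.

A *split* of a four-element set $Y\subset X$ is one of its three partitions into two pairs. A split *occurs at $v$* if the intersection of $Y$ with some block of $w_v$ is one of these two pairs. By laminarity, at most one split of $Y$ occurs at each place.

**Lemma 2.2.** *Let $K$ be a function field. If $Y$ is constant, no split of $Y$ occurs at any place. Otherwise each of the three splits occurs at some place.*

*Proof.* Write $Y=\{a,b,c,e\}$ in any order, and consider the cross-ratio
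$$\chi=\frac{\det(\tilde a,\tilde b)\det(\tilde c,\tilde e)}{\det(\tilde a,\tilde c)\det(\tilde b,\tilde e)}.$$
Then $-\log|\chi|_v=w_v(a,b)+w_v(c,e)-w_v(a,c)-w_v(b,e)$. A block contributes its weight if it induces the split $ab|ce$, minus its weight if it induces $ac|be$, and zero otherwise. So $ab|ce$ occurs at $v$ exactly when $\chi$ has a zero at $v$. An element of $K^*$ has a zero exactly when it is not in $k$. ∎

## 3. One bad place: proof of Theorem A

Call a split *good* if it occurs at a place outside $S$. Since $s\le1$, Lemma 2.2 gives:

$(*)$ *If a four-element set has at most one good split, then it is constant and none of its splits occurs anywhere.*

Two constant sets sharing three points have constant union. It therefore suffices to show that any four consecutive points of $X$ form a constant set.

We will translate the indices freely. By Lemma 2.1, the following are the only possible two-element intersections of a good block with $Y=\{0,1,2,3\}$ and with $Y'=\{0,1,2,4\}$.

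| step | with $Y$ | with $Y'$ |
|---|---|---|
| 1 | $\{2,3\}$ | $\{2,4\}$ |
| 2 | $\{0,2\}$ or $\{1,3\}$ | $\{2,4\}$ |
| 3 | $\{0,3\}$ | $\{1,4\}$ |
| 4 | none | $\{0,4\}$ |

**Claim 1.** *If the type is not $(2,2)$, the last four points of $X$ form a constant set.*

If $n=1$, only step $1$ is possible, and $(*)$ applies.

Let $n=2$, so that $N\ge5$. Number the last five points $0,\dots,4$. Only steps $1$ and $2$ are possible, so by $(*)$ the set $Y'$ is constant and no block meets it in $\{2,4\}$. Hence no block of step $1$ meets $Y$ in $\{2,3\}$. By $(*)$, $Y$ is constant, and so is $Y\cup Y'$.

Let $n\ge3$, and suppose the last four points are not constant. Blocks of step $1$ contain the cycle, so they do not split these points. By $(*)$ there are good relations of steps $2$ and $3$, and so $6\mid n$. Number the cycle $0,\dots,n-1$. On the cycle, a good relation of step $d$ is congruence modulo $d$.

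The relation of step $3$ splits $Y'$, while relations of steps $1$ and $2$ do not. By $(*)$ there is a good relation of step $4$, so $4\mid n$. Then $1$ and $n/2\pm1$ are prime to $n$. Therefore the only possible good split of $\{0,1,n/2,n/2+1\}$ is
$$\{0,n/2\}\mid\{1,n/2+1\}.$$
The relation of step $2$ induces this split, contradicting $(*)$.

**Claim 2.** *If $0,\dots,4$ are consecutive points and $\{1,2,3,4\}$ is constant, then $Y$ is constant.*

Suppose a good relation of step $d\in\{2,3\}$ splits $Y$. Then it identifies $1$ with $1+d$, and this class meets $\{1,2,3,4\}$ in exactly two points. This contradicts Lemma 2.2. So only step $1$ can split $Y$, and $(*)$ applies.

Backward induction now proves the first assertion of Theorem A. It remains to realize the listed types.

*Types with $m+n\le q+1$.* Every self-map $f$ of the set $\mathbb P^1(\mathbb F_q)$ is induced by a rational map over $\mathbb F_q$ of degree at least $2$. To see this, compose with a Möbius map so that $f(\infty)=\infty$. Let $U=\prod(z-a)$, over the $a\in\mathbb F_q$ with $f(a)=\infty$. Choose $W\in\mathbb F_q[z]$ of degree $q+2$ with $W(a)=1$ at those $a$, and $W(a)=f(a)U(a)$ at the others. Then $W/U$ induces $f$, and it has good reduction at every place of $K$.

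*Type $(2,2)$.* By Riemann–Roch there is a nonconstant $t\in K$ whose only pole is $v_0$. Put
$$\phi(z)=\frac{(z-1)^2(z-t)}{z(z-1)(z-t)-1}.$$
Both cubics are monic and integral outside $v_0$. The denominator equals $-1$ at each root of the numerator, so the resultant is $\pm1$. Thus $\phi$ has good reduction outside $v_0$, and it has the orbit $\infty\mapsto1\mapsto0\mapsto t\mapsto0$. ∎

## 4. The global system

In this section $K$ is a number field or a function field, and $s$ is arbitrary.

### Generalities on systems

For a system $w$ and vectors $z_x$ in a Euclidean space, define
$$\operatorname{tr}w=\sum_Bw_B|B|,\qquad E(w)=\sum_{x\ne y}w(x,y),\qquad Q_z(w)=\sum_{x\ne y}\langle z_x,z_y\rangle\, w(x,y).$$
Sums over $x\ne y$ run over ordered pairs. All three quantities are additive in $w$. Since $Q_z([B])=|\sum_{x\in B}z_x|^2-\sum_{x\in B}|z_x|^2$, we have
$$Q_z(w)\ge-\max_x|z_x|^2\cdot\operatorname{tr}w. \tag{1}$$

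Call $w$ *paired* if there is a map $\nu:X\to X$ with no fixed point, with fibres of size at most $2$, and with $\nu(B)\subset B$ for every block $B$. In that case
$$\operatorname{tr}w=\sum_xw(x,\nu x). \tag{2}$$

Let $w^\circ$ be the system obtained from $w$ by replacing each block of size greater than $N/2$ by its complement.

**Lemma 4.1.**

(a) *Every laminar system is paired.*

(b) *If $w$ is laminar, then $w^\circ$ is laminar, its blocks have size at most $N/2$, and $w^\circ\equiv w$.*

(c) *Given a partition of $X$ into parts of size at most $N/2$, there are unit vectors $z_x\in\mathbb R^2$, constant on each part, with $\sum z_x=0$.*

*Proof.* (a) Order $X$ so that every block is an interval; this is possible by induction on the nesting. Let $\nu(x)$ be a neighbour of $x$ lying in the smallest block that contains $x$. If no block contains $x$, take any neighbour.

(b) The kernel of $[X\setminus B]$ is $1-1_B(x)-1_B(y)+1_B(x)1_B(y)$, so $w^\circ\equiv w$. For blocks $A,B$ of $w$, one of $A\cap B$, $A\setminus B$, $B\setminus A$, $X\setminus(A\cup B)$ is empty. This property survives complementing $A$ or $B$. Two sets of size at most $N/2$ that cover $X$ are disjoint, so $w^\circ$ is laminar.

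(c) While there are at least four parts, merge the two smallest. All sizes remain at most $N/2$. The final two or three sizes are the side lengths of a possibly degenerate triangle. Take the directions of its sides. ∎

### Summing over all places

Group the good blocks by step:
$$\sum_{v\notin S}w_v=\sum_{d\mid n}G_d .$$
By Lemma 2.1, each $G_d$ is laminar. Let $S'$ be the set of nonarchimedean places in $S$, and put $s'=|S'|$. Define
$$F'=\sum_{v\in S'}w_v^\circ+G_1^\circ+\sum_{d\mid n,\ d>1}G_d,\qquad F=F'+\sum_{v\text{ archimedean}}F_v .$$
Here $F_v$ is a system with $F_v\equiv\lambda_v$, constructed in Section 6. For function fields, $F=F'$.

We have $F\equiv\sum_v\lambda_v=0$. So there are real numbers $h_x$ with
$$F(x,y)=h_x+h_y\ge0\qquad(x\ne y).$$
Put $H=\sum_xh_x$ and $T=\operatorname{tr}F$. Then
$$E(F)=2(N-1)H,\qquad Q_z(F)=2\Big\langle\sum z_x,\sum h_xz_x\Big\rangle-2\sum h_x|z_x|^2 . \tag{3}$$
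In particular $H\ge0$, with equality only if $F=0$.

If some $h_x=-b$ is negative, then all the others are at least $b$. Consequently, for real numbers $c_x$,
$$\sum_x c_xh_x\ge0\quad\text{whenever}\quad 0\le c_x\le\tfrac12\sum_yc_y\ \text{ for all }x. \tag{4}$$

Let $\nu:X\to X$ have no fixed point and have fibres of size at most $c$, where $c\ge2$. The numbers $c_x=c-|\nu^{-1}(x)|$ lie in $[0,c]$ and have sum $(c-1)N\ge2c$. So (4) gives
$$\sum_xF(x,\nu x)=H+\sum_x|\nu^{-1}(x)|\,h_x\le(c+1)H. \tag{5}$$

The key step is to decompose $F'$ in two ways, one to bound its trace and one to bound $E(F')$.

**Proposition 4.2.**

(a) *$F'$ is a sum of at most $s'+\omega+2$ paired systems. Hence $\operatorname{tr}F'\le3(s'+\omega+2)H$.*

(b) *$E(F')\le(s'+\omega+1)T-\operatorname{tr}F'$.*

*Proof.* (a) The systems $w_v^\circ$, $G_1^\circ$ and, if $n>1$, $G_n$ are laminar, hence paired.

Assign each divisor $d$ with $1<d<n$ to a prime $\ell\mid n$ such that $d\mid n/\ell$. Fix $\ell$, and put $e=n/\ell$ and $\nu=\phi^e$. By Lemma 2.1, $\nu$ maps each block of each $G_d$ assigned to $\ell$ into itself. It has no fixed point in $X$, because $0<e<n$. Its fibres have size at most $2$, because $\nu(i)$ is either $i+e$ or $i+e-n$. So the sum of the $G_d$ assigned to $\ell$ is paired.

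The trace bound follows from (2) and (5).

(b) Let $f$ be a system such that $F-f$ is also a system. Suppose there are unit vectors $z_x$, constant on each block of $f$, with $Q_z(F)\le0$. Then $Q_z(f)=E(f)$, and (1) gives
$$E(f)=Q_z(F)-Q_z(F-f)\le T-\operatorname{tr}f. \tag{6}$$
By (3), the condition $Q_z(F)\le0$ holds whenever $\sum z_x=0$. It suffices to write $F'$ as a sum of $s'+\omega+1$ systems satisfying (6).

For $f=w_v^\circ$ or $f=G_1^\circ$, apply Lemma 4.1(c) to the partition of $X$ into maximal blocks and remaining singletons.

Now assign each divisor $d>1$ of $n$ to a prime $\ell\mid d$. Let $f_\ell$ be the sum of the $G_d$ assigned to $\ell$. Every block of $f_\ell$ lies in one residue class modulo $\ell$.

- If $\ell\ge3$, these classes have size at most $\lceil N/3\rceil\le N/2$, and Lemma 4.1(c) applies.
- If $\ell=2$, take $z_i=(-1)^i$. For even $N$ we have $\sum z_i=0$. For odd $N$ we have $\sum z_i=1$, so (3) gives $Q_z(F)=-4\sum_{i\text{ odd}}h_i$. This is at most $0$ by (4), since there are at least two odd indices. ∎

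We also need the estimate
$$\omega\le3+\sqrt N/10. \tag{7}$$
It holds because $N\ge n\ge(\omega+1)!\ge100(\omega-3)^2$ when $\omega\ge4$.

## 5. Function fields: proof of Theorem B

Let $X$ be nonconstant, and put $r=s+\omega+2$.

If $F=0$, then every block of every $w_v$ has at least $N-1$ elements. Then no split occurs, and $X$ is constant by Lemma 2.2. Hence $F\ne0$ and $H>0$.

**The explicit bound.** Proposition 4.2 and (3) give
$$T\le3rH,\qquad 2(N-1)H\le(r-2)T. \tag{8}$$
Therefore $N\le1+\frac32r(r-2)\le\frac32(s+\omega+1)^2$. By (7),
$$\Big(\sqrt{2/3}-\tfrac1{10}\Big)\sqrt N\le s+4 .$$
Since $\sqrt{2/3}-\frac1{10}>1/\sqrt2$, we obtain $N\le2(s+4)^2$.

**The asymptotic bound.** We improve the constant $3$ in (8) to $2+o(1)$. Let $\nu$ have no fixed point and have fibres of size at most $2$. Put
$$\varepsilon_x=|\nu^{-1}(x)|-1\in\{-1,0,1\},\qquad V=\sum_x\varepsilon_xh_x .$$
Then $\sum\varepsilon_x=0$ and $\sum_xF(x,\nu x)=2H+V$. By (5), $V\le H$. We claim that
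$$V\le4H\sqrt{r/N}. \tag{9}$$

We may assume $V>0$. Take the real numbers $z_x=\varepsilon_x-V/(2H)$. They satisfy
$$|z_x|\le\tfrac32,\qquad \sum z_x=-\frac{NV}{2H},\qquad \sum h_xz_x=\frac V2 .$$
So (1) and (3) give
$$\frac{NV^2}{2H}\le\frac94T-2\sum h_xz_x^2 .$$
If some $h_x=-b$ is negative, it is the only negative one, and $H\ge(N-2)b\ge2b$. In every case, therefore, $-2\sum h_xz_x^2\le\frac94H$. Using $T\le3rH$ and $r\ge2$, we get
$$NV^2\le\tfrac92(3r+1)H^2\le16rH^2,$$
which is (9).

By (2), (9) and Proposition 4.2(a), we have $T\le rH(2+4\sqrt{r/N})$. The second inequality in (8) becomes
$$N-1\le r(r-2)\big(1+2\sqrt{r/N}\big).$$
If $N\ge r^2$, this gives $N\le r^2+2r^{3/2}$. The same bound is trivial if $N<r^2$. Since $\omega\le\log_2N\le\log_2(2(s+4)^2)$, we conclude that $N\le s^2+O(s^{3/2})$ for $s\ge1$. For $s=0$ and type $(2,2)$, the table in Section 3 allows only two splits, so Lemma 2.2 and Theorem A show that there are no nonconstant orbits.

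**Sharpness.** Suppose $X$ is a finite set of at least two $S$-integers whose nonzero differences are $S$-units. For any map $f:X\to X$, the polynomial
$$\phi(z)=\prod_{x\in X}(z-x)+\sum_{x\in X}f(x)\prod_{y\ne x}\frac{z-y}{x-y} \tag{10}$$
is monic, has $S$-integral coefficients and induces $f$. In particular it has good reduction outside $S$.

Take $K=\mathbb F_q(t)$, let $S$ consist of the $q+1$ places of degree one, and let
$$X=\{a+bt:a,b\in\mathbb F_q\}.$$
Choosing $f$ to be a cyclic permutation gives a cycle of length $q^2=(s-1)^2$. It is nonconstant because $q^2>q+1$.

For general $s\ge3$, let $q$ be the largest prime not exceeding $s-1$, and enlarge $S$. The prime number theorem gives $q^2=(1+o(1))s^2$. ∎

**Corollary 5.1.** *Suppose that $\deg\phi\ge2$ and that $\phi$ is not conjugate over $K$ to a map defined over $k$. Then every finite orbit satisfies $N\le\max\{2\deg\phi,\ 2(s+4)^2\}$. If $s\le1$, then $N\le2\deg\phi$.*

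The last bound improves the bound $6(\deg\phi)^3+3$ of [Fa, §7].

*Proof.* By Theorems A and B, it suffices to exclude a constant orbit with $N>2\deg\phi$. Conjugate so that such an orbit lies in $\mathbb P^1(k)$, and write $\phi=[\Phi_0:\Phi_1]$. Choose a $k$-linear map $K\to k$ that does not kill all the coefficients. Applying it to the coefficients gives forms $\Psi_0,\Psi_1$ over $k$, not both zero.

Let $x\in X$, with lifts of $x$ and $\phi(x)$ chosen in $k^2$. Both $(\Phi_0,\Phi_1)$ and $(\Psi_0,\Psi_1)$ send the lift of $x$ to a multiple of the lift of $\phi(x)$. So the form $\Phi_0\Psi_1-\Phi_1\Psi_0$, of degree $2\deg\phi$, vanishes on $X$ and is therefore zero. Thus $\phi=[\Psi_0:\Psi_1]$ is defined over $k$, a contradiction. ∎

## 6. Number fields: proof of Theorem C

**Lemma 6.1.** *Let $X\subset\mathbb P^1(\mathbb C)$ have $N\ge4$ points. There are a system $u$ with $u(x,y)\equiv-\log|\det(\tilde x,\tilde y)|$, a map $\nu:X\to X$ with no fixed point and with fibres of size at most $5$, and unit vectors $\xi_x\in\mathbb R^3$ with $\sum\xi_x=0$, such that:*

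(a) $\operatorname{tr}u\le\sum_xu(x,\nu x)+\frac43N$;

(b) $E(u)\ge N(N-2)/4$;

(c) $E(u)\le4Q_\xi(u)+2N$.

*Proof.* **The coordinate.** Consider the function $\sum_x\log\|\gamma\tilde x\|$ of $\gamma\in\mathrm{SL}_2(\mathbb C)$, with the Hermitian norm. Let $\gamma$ have singular values $\sigma\ge\sigma^{-1}$. Since the points of $X$ are distinct, all but at most one of the norms $\|\gamma\tilde x\|$ are at least $c\sigma$, and all are at least $c/\sigma$. Here $c>0$ is independent of $\gamma$. So the function is at least $(N-2)\log\sigma-O(1)$, and it attains a minimum.

Change the coordinate so that the minimum is at the identity. Take unit lifts $\tilde x=(\alpha_x,\beta_x)$, and define the unit vectors
$$\xi_x=\big(2\operatorname{Re}\alpha_x\bar\beta_x,\ 2\operatorname{Im}\alpha_x\bar\beta_x,\ |\alpha_x|^2-|\beta_x|^2\big).$$
The derivative of the function along traceless Hermitian matrices vanishes, and this says that $\sum\xi_x=0$.

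Put $p_x=\xi_x/2$ and $\tau=\tau(x,y)=\langle\xi_x,\xi_y\rangle$. The chordal distance is
$$\rho=\rho(x,y)=|\det(\tilde x,\tilde y)|=|p_x-p_y|=\sqrt{(1-\tau)/2}\in(0,1].$$

**The map $\nu$.** Let $\nu(x)$ be a point of $X\setminus\{x\}$ nearest to $x$. Suppose $y\ne y'$ and $\nu(y)=\nu(y')=x$. Then $yy'$ is a longest side of the spherical triangle $xyy'$, so the angle at $x$ exceeds $\pi/3$. (If the triangle is degenerate, that angle is $\pi$.) Hence the fibres of $\nu$ have size at most $5$.

**The system $u$.** For $0<R\le1$, define a system $b_R$ as follows. The weight of $B$ is the volume of the set of $c\in\mathbb R^3$ with $\{x:|p_x-c|<R/2\}=B$, divided by the volume of a ball of radius $R/2$. By the formula for the volume of the intersection of two balls,
$$b_R(x,y)=1-\frac{3\rho}{2R}+\frac{\rho^3}{2R^3}\quad\text{if }\rho\le R,$$
and $b_R(x,y)=0$ otherwise. The blocks containing $x$ have total weight at most $1$, and there are none if $R\le\rho(x,\nu x)$.

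Next, give $S^2\times(0,\infty)$ the product of the uniform probability measure and Lebesgue measure. Define a system $a$ by giving $B$ eight times the measure of the set of $(\eta,\theta)$ with $\{x:\langle p_x,\eta\rangle>\theta\}=B$. The mean of $|\langle p,\eta\rangle|$ over $S^2$ is $|p|/2$. By the symmetry $\eta\mapsto-\eta$, the half-spaces containing $p_x$ have measure $1/8$, and those containing exactly one of $p_x,p_y$ have measure $\rho/4$. So $a(x,y)=1-\rho$, and the blocks containing $x$ have total weight at most $1$.

Set
$$u=\int_0^1b_R\,\frac{dR}R+\frac13b_1+a .$$
The integral has kernel $-\log\rho-\frac43+\frac32\rho-\frac16\rho^3$. Hence $u(x,y)=-\log\rho$. The blocks of $u$ containing $x$ have total weight at most $-\log\rho(x,\nu x)+\frac43$. This proves (a).

**Proof of (b).** Since $\sum\xi_x=0$, we have $\sum_{x\ne y}\tau=-N$. Now sum the inequality $-\log\rho\ge(1-\rho^2)/2=(1+\tau)/4$ over $x\ne y$.

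**Proof of (c).** Write $2u=g(\tau)+\log2$, where $g(\tau)=-\log(1-\tau)$. For $-1\le\tau<1$,
$$g(\tau)\le\tau g(\tau)+\tau,\qquad \tau g(\tau)\ge\tau^2\log2 .$$
The first inequality is $-y\log y\le1-y$ with $y=1-\tau$. The second follows from $g(\tau)=\tau\int_0^1(1-\tau y)^{-1}dy$.

Put $W=\sum_{x\ne y}\tau g(\tau)$, so that $W=2Q_\xi(u)+N\log2$. The symmetric $3\times3$ matrix $M=\sum\xi_x\xi_x^{\mathsf T}$ has trace $N$. Hence $\sum_{x,y}\tau^2=\operatorname{Trace}(M^2)\ge N^2/3$, where the sum includes $x=y$. It follows that $3W\ge(N^2-3N)\log2$. Therefore
$$\begin{aligned}2E(u)&\le W-N+(N^2-N)\log2\\&\le4W+(2\log2-1)N\\&=8Q_\xi(u)+(6\log2-1)N .\end{aligned}$$
Since $6\log2-1<4$, this proves (c). ∎

*Proof of Theorem C.* We may assume $N\ge10$. For each archimedean place $v$, let $D_v\in\{1,2\}$ be the local degree, so that $\sum D_v=D$. Apply Lemma 6.1 to the corresponding embedding of $X$ to get a system $u_v$, and put $F_v=D_vu_v$. Then $F_v\equiv\lambda_v$, as required in Section 4.

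By (3) and Lemma 6.1(b), we have $2(N-1)H\ge DN(N-2)/4$. Hence $H>0$ and
$$DN\le9H. \tag{11}$$

By Lemma 6.1(a) and (5) with $c=5$, we have $\operatorname{tr}F_v\le6H+\frac43D_vN$. Together with Proposition 4.2(a) and (11), this gives
$$T\le6(s-s')H+12H+3(s'+\omega+2)H\le3(2s+\omega+6)H .$$

Let $\xi$ be the family of unit vectors attached to an archimedean place $v$. By (3), $Q_\xi(F)\le0$. Applying (1) to $F-F_v$ gives $Q_\xi(F_v)\le T$. So Lemma 6.1(c) gives $E(F_v)\le4T+2D_vN$. Adding these inequalities to Proposition 4.2(b) and using (11), we get
$$2(N-1)H\le(4s+\omega+1)T+18H .$$

Substitute the bound for $T$ and divide by $2H$:
$$\begin{aligned}N&\le10+\tfrac32(4s+\omega+1)(2s+\omega+6)\\&=10+12\Big(s+\frac{3\omega+13}8\Big)^2-12\Big(\frac{\omega+11}8\Big)^2\\&\le12\Big(s+\frac{3\omega+13}8\Big)^2 .\end{aligned}$$
By (7),
$$\Big(\frac1{\sqrt{12}}-\frac3{80}\Big)\sqrt N\le s+\frac{11}4 .$$
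The coefficient on the left exceeds $1/4$, so $N\le16(s+3)^2$. ∎

**Corollary 6.2.** *Let $K$ be a number field of degree $D$.*

(a) *A finite orbit in $K$ of a monic polynomial over $\mathcal O_K$ has at most $16(D+3)^2$ points.*

(b) *A subset of $K$ whose nonzero differences are all $S$-units has at most $16(s+3)^2$ elements. In particular, the Lenstra constant of $K$, the largest size of a subset whose nonzero differences are units, is at most $16(D+3)^2$.*

*Proof.* For (a), take $S$ to be the set of archimedean places. For (b), it suffices to treat finite sets. Translate the set so that it contains $0$, and use (10) to make it a cycle. ∎

The classical bounds here are exponential in $D$: Pezda's $2^{D+1}(2^D-1)$ for the cycles in (a) [Pe], and $2^D$ for the Lenstra constant [Le].

## References

[AP] N. Alon and P. Pudlák, *Equilateral sets in $l_p^n$*, Geom. Funct. Anal. 13 (2003).

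[Be] R. Benedetto, *Preperiodic points of polynomials over global fields*, J. reine angew. Math. 608 (2007).

[CP1] J. K. Canci and L. Paladino, *Preperiodic points for rational functions defined over a global field in terms of good reduction*, Proc. Amer. Math. Soc. 144 (2016); arXiv:1403.2293.

[CP2] J. K. Canci and L. Paladino, *On preperiodic points of rational functions defined over $\mathbb F_p(t)$*, arXiv:1601.07293.

[De] M. Deza, *Solution d'un problème de Erdős–Lovász*, J. Combin. Theory Ser. B 16 (1974).

[DE] A. Douady and C. Earle, *Conformally natural extension of homeomorphisms of the circle*, Acta Math. 157 (1986).

[DP] J. Doyle and B. Poonen, *Gonality of dynatomic curves and strong uniform boundedness of preperiodic points*, Compos. Math. 156 (2020).

[Fa] S. Fabiani, *Cycles for rational maps over global function fields with one prime of bad reduction*, arXiv:2010.03474.

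[FL] C. Fefferman and R. de la Llave, *Relativistic stability of matter I*, Rev. Mat. Iberoamericana 2 (1986).

[JX] Z. Ji and J. Xie, *Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation*, arXiv:2607.12561.

[Le] H. W. Lenstra, Jr., *Euclidean number fields of large degree*, Invent. Math. 38 (1977).

[MS1] P. Morton and J. H. Silverman, *Rational periodic points of rational functions*, Int. Math. Res. Not. (1994).

[MS2] P. Morton and J. H. Silverman, *Periodic points, multiplicities, and dynamical units*, J. reine angew. Math. 461 (1995).

[Pe] T. Pezda, *Polynomial cycles in certain local domains*, Acta Arith. 66 (1994).

[Ya] J. W. Yap, *On the number of small points for rational maps*, arXiv:2510.12039.

[Zh] R. Zhang, *Dynamical uniform boundedness for unicritical polynomials*, arXiv:2609.13431.
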